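\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round,authoryear]{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\rd}{\mathrm d}
\newcommand{\KL}{D_{\mathrm{KL}}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bl}{\bar\lambda}
\allowdisplaybreaks

\title{On the Hypercontractivity of the $\varphi^4$ Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
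\maketitle

\begin{abstract}
We study the ground state measure of the $\varphi^4$ Hamiltonian. We prove that its logarithmic Sobolev constant lies between $cm/\log(2+\bl)$ and $2m$, where $m$ is the mass gap, $\bl$ is a dimensionless coupling constant and $c$ is universal. For the $\varphi^4_2$ and $\varphi^4_3$ models, $\bl$ stays bounded when the lattice spacing goes to zero and the volume goes to infinity at fixed mass gap. Hence Nelson's hypercontractivity of the free field persists in these interacting theories, at any coupling, whenever there is a uniform mass gap. The rate is optimal up to a logarithm as the critical point is approached, and it tends to Nelson's sharp rate at weak coupling. The proof treats two time slices of the field as a two-node Gibbs distribution and derives a strong data processing inequality for it along a diffusion, without any convexity.
\end{abstract}

\section{Introduction}\label{sec:intro}

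Hypercontractivity and the logarithmic Sobolev inequality (LSI) are now basic tools for the analysis of Markov processes, and both have roots in quantum field theory. \citet{nelson} proved the sharp hypercontractive estimate for the semigroup of the free Hamiltonian of mass $m$. \citet{gross75} showed that this estimate is equivalent to an LSI with constant $2m$ for the Gaussian vacuum. The constant depends neither on the volume nor on an ultraviolet cutoff. The same property of an interacting Hamiltonian, relative to its own ground state, is called \emph{intrinsic} hypercontractivity \citep{daviessimon}. It is harder to obtain, because the ground state is not explicit.

In this work, we determine up to a logarithm the LSI constant of the ground state of
\begin{equation}\label{eq:H}
H=-\frac12\Delta_\varphi+V(\varphi),\qquad
V(\varphi)=\eps^d\sum_{x\in\Lambda}\Big(\frac12|\nabla_\eps\varphi_x|^2+\frac\lambda4\varphi_x^4+\frac a2\varphi_x^2-h_x\varphi_x\Big).
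\end{equation}
Here $\Lambda=\eps\Z^d/L\Z^d$ with $L/\eps$ even, $\nabla_\eps$ is the lattice gradient, $\lambda>0$, $a\in\R$ and $h\in\R^\Lambda$. The space dimensions $d=1,2$ give the $\varphi^4_2$ and $\varphi^4_3$ field theories. In these theories renormalization forces $a\to-\infty$ as $\eps\to0$, so $V$ is very far from convex. The choice $\eps=1$ gives the quantum anharmonic crystal.

Let $m$ be the spectral gap of $H$ at $h=0$. For $d\le2$ and $h=0$, we prove that the optimal LSI constant $\rho$ satisfies
\begin{equation}\label{eq:main}
\frac{c\,m}{\log\big(2+\lambda m^{d-3}+\lambda m^{-3}L^{-d}\big)}\ \le\ \rho\ \le\ 2m .
\end{equation}
Neither $\eps$ nor $a$ appears in \eqref{eq:main}. In particular, for fixed $\lambda$ and $L\ge1$, hypercontractivity holds uniformly in the cutoffs if and only if the mass gap is uniformly positive. The lower bound remains valid for every external field $h$, and it has a version for the anharmonic crystal in all dimensions. We also show that $\rho/(2m)\to1$ at weak coupling.

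For finitely many degrees of freedom, intrinsic hypercontractivity goes back to \citet{eckmann} and \citet{daviessimon}, without control of the constants as the number of degrees of freedom grows. Dimension-free constants for strongly convex $V$ follow from \citet{bl}. Recently, \citet{gross24} proved a dimension-free perturbation theorem. It requires exponential moments of the perturbation of both signs, which fails for a quartic perturbation of a Gaussian vacuum. \citet{bg} constructed the $\varphi^4_3$ Hamiltonian on a fixed torus probabilistically and proved that its spectrum is discrete. They showed that the eigenfunctions lie in $L^2(\log L)^\alpha$ of their boundary measure, short of $L^p$ for any $p>2$.

The closest result is due to \citet{bd}, who proved an LSI for the \emph{space-time} $\varphi^4_2$ and $\varphi^4_3$ measures when the susceptibility is bounded. Their inequality governs the stochastic quantization dynamics. Applied to a function of one time slice it loses a factor $1/\eps$, so it gives no bound for the vacuum. They also note that their constant is far from the expected one near the critical point. We know of no earlier LSI for the $\varphi^4_2$ or $\varphi^4_3$ vacuum that is uniform in both cutoffs, at any positive coupling.

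Our starting point is the analysis of two-node Gibbs samplers by \citet{yuan}. They represent a conditional distribution by a diffusion, along which the KL divergence dissipates as a Fisher information. Strong convexity gives them an LSI along the diffusion, and hence a strong data processing inequality. We apply this dissipation argument to two time slices of the field, with the logic reversed: we first prove a strong data processing inequality without any LSI, and then deduce the LSI. The first step needs a cutoff-independent bound on the correlation between two pinned slices. A loss that is polynomial in $\bl$ is harmless there, because it is offset by separating the slices by a logarithmic multiple of $1/m$. This is why \eqref{eq:main} is nearly sharp.

Several other ideas are borrowed. The diffusion that we use is the stochastic localization of \citet{eldan}, and we follow \citet{bd} in controlling it by the correlation inequality of \citet{dss}. Heat flow proofs of entropy subadditivity and the duality with Brascamp--Lieb inequalities are due to \citet{cll} and \citet{cce}. Related entropy inequalities for weakly dependent variables, under LSI assumptions, appear in \citet{marton}. The comparison of monotone functions with linear ones follows \citet{newman}. The passage from one hypercontractive estimate to an LSI is classical \citep{shk,gross75,dsc}.

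Section~\ref{sec:prelim} collects notation and correlation inequalities. Section~\ref{sec:twonode} proves the data processing inequality for general two-node distributions, and Section~\ref{sec:main} applies it to \eqref{eq:H}. Section~\ref{sec:small} treats weak coupling, and Section~\ref{sec:discussion} lists open questions. Appendix~\ref{app} contains the deferred proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
The letters $c,C$ denote positive universal constants. We equip $\R^\Lambda$ with the inner product $\langle u,v\rangle=\eps^d\sum_xu_xv_x$, which defines $\nabla$, $\Delta_\varphi$ and Brownian motion. The Fourier transform is $\hat f(p)=\eps^d\sum_xf(x)e^{-ip\cdot x}$ for $p\in\Lambda^*=\frac{2\pi}L\Z^d\cap(-\pi/\eps,\pi/\eps]^d$. The mass $m$ always refers to $h=0$. We define the dimensionless coupling
\begin{equation}\label{eq:bl}
\bl=\frac{\lambda}{m^3L^d}\sum_{p\in\Lambda^*}\Big(1+\frac{|p|^2}{m^2}\Big)^{-35/34}.
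\end{equation}
The exponent is slightly larger than one. Comparing the sum over $p\ne0$ with an integral, or bounding each term by one, gives
\begin{equation}\label{eq:blbound}
\bl\le C\lambda\big(m^{d-3}+m^{-3}L^{-d}\big)\quad\text{if }d\le2,\qquad
\bl\le\lambda m^{-3}\eps^{-d}\quad\text{for all }d .
\end{equation}

\subsection{Ground State Background}
The operator $H$ has discrete spectrum and a unique normalized positive ground state $\psi$, with energy $E_0$. The vacuum measure is $\nu=\psi^2\rd\varphi$. The operators $P_t=\psi^{-1}e^{-t(H-E_0)}\psi$ form the Markov semigroup of the diffusion
\begin{equation}\label{eq:diffusion}
\rd X_t=\nabla\log\psi(X_t)\,\rd t+\rd W_t .
\end{equation}
It is reversible for $\nu$, with Dirichlet form $\mathcal E(f)=\frac12\E_\nu|\nabla f|^2$. We write $(X_t)_{t\in\R}$ for the stationary process.

We let $\rho$ be the largest constant such that $\Ent_\nu(f^2)\le\frac2\rho\E_\nu|\nabla f|^2$ for all $f$. Equivalently, $\KL(\mu\|\nu)\le\frac1{2\rho}I(\mu\|\nu)$ for all $\mu$, where $I$ is the relative Fisher information. It suffices to test smooth functions that have bounded gradient and lie between two positive constants. Since an LSI implies a Poincar\'e inequality, $\rho\le2m$ when $h=0$.

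A random vector is \emph{associated} if any two coordinatewise increasing functions of it are nonnegatively correlated. Increasing functions of independent associated vectors are associated. A variable $A$ is \emph{$\sigma$-sub-Gaussian} under $\pi$ if $\E_\pi e^{\theta(A-\E_\pi A)}\le e^{\theta^2\sigma^2/2}$ for all $\theta\in\R$. By H\"older's inequality, the parameter $\sigma$ is subadditive. The variational formula for the KL divergence gives
\begin{equation}\label{eq:DV}
(\E_\mu A-\E_\pi A)^2\le2\sigma^2\KL(\mu\|\pi).
\end{equation}

\subsection{Correlation Inequalities}
For a space-time point $z=(t,x)$, write $\varphi_z=X_t(x)$ and $\int\rd z=\int\rd t\,\eps^d\sum_x$. Fix $T>0$, and let $\omega=M+s\delta_0+s'\delta_T$ with $M,s,s'\ge0$. Take the stationary process with $h=0$ and with $a+M$ in place of $a$, and reweight its law by $\exp(-\frac s2|X_0|^2-\frac{s'}2|X_T|^2)$. We call $M$ the added mass and $s,s'$ the pinning strengths. The two-point function and the fourth cumulant of the resulting law are denoted by $S^\omega$ and $u_4^\omega$. We set
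\[
G^\omega(t,t')=\eps^d\sum_xS^\omega\big((t,0),(t',x)\big),\qquad
\gamma_M=G^M(0,0),\qquad\chi_M=\int G^M(0,t)\,\rd t .
\]
We abbreviate $\gamma=\gamma_0$ and $S(z)=S^0(0,z)$. The composition of kernels is denoted by $\circ$.

\begin{lemma}\label{lem:corr}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item\label{gks} $S^\omega$ is nonnegative, and it is decreasing in $M$, $s$ and $s'$.
\item\label{dss} Let $h,u,v\in\R^\Lambda$. The law of $(X_0,X_T)$ in the external field $h$, reweighted by
\[
\exp\Big(-\frac s2|X_0|^2-\frac{s'}2|X_T|^2+\langle u,X_0\rangle+\langle v,X_T\rangle\Big),
\]
is associated, and its covariances satisfy $0\le\Cov(\varphi_z,\varphi_{z'})\le S^{s\delta_0+s'\delta_T}(z,z')$.
\item\label{tree} $0\le-u_4^\omega(z_1,\dots,z_4)\le6\lambda\int\prod_{i=1}^4S^\omega(z_i,z)\,\rd z$.
\item\label{res} $S^\omega\le S^{\omega+M}+M\,S^{\omega+M}\circ S^\omega$ pointwise, for every $M\ge0$.
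\item\label{mass} $M\chi_M\le1+3\lambda\int S(z)^2\rd z$. For $M_1<M_2$, we have $\gamma_{M_1}-\gamma_{M_2}\le\int_{M_1}^{M_2}\!\int G^M(0,t)^2\,\rd t\,\rd M$.
\item\label{ir} The spatial Fourier transform of $S$ satisfies $\int\hat S(t,p)\,\rd t\le\pi^2/(4|p|^2)$ for $p\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We discretize time and apply known inequalities for finite ferromagnets. The details are in Appendix~\ref{app:corr}.
\end{proof}

\section{Data processing for two nodes without convexity}\label{sec:twonode}

\begin{assumption}\label{ass}
The distribution $\pi$ of $(X,Y)\in\R^N\times\R^N$ has all exponential moments. There are a constant $\gamma$ and matrices $K_s$ with $\|K_s\|_{\rm op}\le k_s$ such that every tilt
\[
\pi_{s,s'}^{u,v}\propto\exp\Big(-\frac s2|x|^2-\frac{s'}2|y|^2+\langle u,x\rangle+\langle v,y\rangle\Big)\pi,\qquad s,s'\ge0,\quad u,v\in\R^N,
\]
has the following properties. It is associated. The covariance matrices of $X$ and of $Y$ have operator norm at most $\gamma$. If $s=s'$, then $\Cov(X_i,Y_j)\le K_s(i,j)$ for all $i,j$.
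\end{assumption}

We attach to each node a Gaussian neighbor, by setting
\[
Z_s=(Z^X_s,Z^Y_s)=(sX+W_s,\ sY+W_s'),
\]
where $W,W'$ are Brownian motions independent of each other and of $(X,Y)$. The pair $(X,Z^X_s/s)$ is a two-node distribution with quadratic coupling as in \citet{yuan}, with step size $1/s$. Given $Z_s=(u,v)$, the law of $(X,Y)$ is $\pi_{s,s}^{u,v}$.

Let $\mu=F\pi$ be a probability measure, where $F$ lies between two positive constants. We write $\E_\mu$ and $\E_\pi$ according to the law of $(X,Y)$. The next lemma is the dissipation identity behind Lemma~3.2 of \citet{yuan}, for the diffusion $Z$.

\begin{lemma}\label{lem:debruijn}
Let $D(s)$ be the KL divergence between the laws of $Z_s$ under $\mu$ and under $\pi$. Then $D(0)=0$, $D(\infty)=\KL(\mu\|\pi)$, and
\[
D'(s)=\frac12\,\E_\mu\big|\E_\mu[(X,Y)\,|\,Z_s]-\E_\pi[(X,Y)\,|\,Z_s]\big|^2 .
\]
The same holds for $X$ and $Z^X_s$ alone, with $D(\infty)=\KL(\mu^X\|\pi^X)$.
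\end{lemma}
\begin{proof}
The relative density of $Z_s$ is $F_s(z)=\E_\pi[F\,|\,Z_s=z]$. Under $\pi$, the process $Z$ is a diffusion with unit diffusion coefficient in its own filtration. The bounded martingale $F_s(Z_s)$ starts at $1$, converges to $F(X,Y)$, and has quadratic variation $|\nabla F_s|^2\rd s$. It\^o's formula for $F_s\log F_s$ gives $D'(s)=\frac12\E_\mu|\nabla\log F_s|^2$. By Bayes' formula, $\nabla\log F_s$ is the difference of the two conditional means.
\end{proof}

The two nodes interact through the conditional mean $\alpha_s(u,v)=\E_\pi[X\,|\,Z_s=(u,v)]$. Concentration of this nonlinear function would usually come from an LSI. We obtain it from monotonicity.

\begin{lemma}\label{lem:subg}
Under Assumption~\ref{ass}, let $e\in\R^N$ be a unit vector. Under $\pi(\,\cdot\,|\,Z^X_s=u)$, the variable $\langle e,\alpha_s(u,Z_s^Y)\rangle$ is $\sigma$-sub-Gaussian with $\sigma^2=2k_s^2(s+\gamma s^2)$.
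\end{lemma}
\begin{proof}
All expectations in this proof are conditional on $Z^X_s=u$, so that $(X,Y)\sim\pi_{s,0}^{u,0}$. The vector $B=Z^Y_s=sY+W_s'$ is associated. Every linear tilt of the law of $Y$ has covariance at most $\gamma$. By Taylor's formula for the log-Laplace transform, $\langle w,B\rangle$ is therefore sub-Gaussian with parameter $|w|\sqrt{s+\gamma s^2}$, for every $w$.

Write $e=e_+-e_-$ with nonnegative vectors of disjoint supports. Let $A(v)=\langle e_+,\alpha_s(u,v)\rangle$ and $w=K_s^\top e_+$. The derivative of the $i$-th entry of $\alpha_s$ in $v_j$ is $\Cov(X_i,Y_j)$ under $\pi_{s,s}^{u,v}$, which lies in $[0,K_s(i,j)]$. Hence both $A$ and $A'=\langle w,\cdot\rangle-A$ are increasing. For $\theta\in\R$, the functions $e^{\theta A}$ and $e^{\theta A'}$ are monotone in the same direction. Association and Jensen's inequality give
\[
\E e^{\theta\langle w,B-\E B\rangle}\ge\E e^{\theta(A-\E A)}\,\E e^{\theta(A'-\E A')}\ge\E e^{\theta(A-\E A)} .
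\]
So $A(B)$ is sub-Gaussian with parameter $k_s|e_+|\sqrt{s+\gamma s^2}$. The same holds for $e_-$, and $|e_+|+|e_-|\le\sqrt2$.
\end{proof}

\begin{theorem}[Strong data processing inequality with monotonicity]\label{thm:twonode}
Under Assumption~\ref{ass}, let $J=\int_0^\infty k_s^2\,(s+\gamma s^2)\,\rd s$ be finite, and let $r=(1+2\sqrt J)^2$. Then for every $\mu$ as above,
\begin{equation}\label{eq:subadd}
\KL(\mu^X\|\pi^X)+\KL(\mu^Y\|\pi^Y)\le r\,\KL(\mu\|\pi).
\end{equation}
Moreover, $\E_\pi[f(X)g(Y)]\le\|f\|_{L^r(\pi^X)}\|g\|_{L^r(\pi^Y)}$ for all $f,g\ge0$.
\end{theorem}
\begin{proof}
Let $\zeta^X_s=\E_\mu[X\,|\,Z_s]-\alpha_s(Z_s)$. The tower property gives
\[
\E_\mu[X\,|\,Z^X_s]-\E_\pi[X\,|\,Z^X_s]=\E_\mu[\zeta^X_s\,|\,Z^X_s]+\Delta^X_s,
\]
where $\Delta^X_s=\E_\mu[\alpha_s(Z_s)\,|\,Z^X_s]-\E_\pi[\alpha_s(Z_s)\,|\,Z^X_s]$. By Lemma~\ref{lem:subg} and \eqref{eq:DV}, $|\Delta_s^X|^2$ is at most $4k_s^2(s+\gamma s^2)$ times the KL divergence between the two conditional laws of $Z^Y_s$ given $Z^X_s$. The chain rule and the ordinary data processing inequality then yield
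\[
\E_\mu|\Delta^X_s|^2\le4k_s^2(s+\gamma s^2)\,\KL(\mu\|\pi).
\]
Define $\zeta^Y_s$ and $\Delta^Y_s$ symmetrically. We apply Lemma~\ref{lem:debruijn} to each marginal, and then use the inequalities of Minkowski and Jensen. This shows that the square root of the left side of \eqref{eq:subadd} is at most
\[
\Big(\frac12\int_0^\infty\E_\mu\big[|\zeta^X_s|^2+|\zeta^Y_s|^2\big]\rd s\Big)^{1/2}
+\Big(\frac12\int_0^\infty\E_\mu\big[|\Delta^X_s|^2+|\Delta^Y_s|^2\big]\rd s\Big)^{1/2}.
\]
The first term equals $\KL(\mu\|\pi)^{1/2}$ by Lemma~\ref{lem:debruijn}. The second is at most $2\sqrt J\,\KL(\mu\|\pi)^{1/2}$. This proves \eqref{eq:subadd}.

For the last claim, we may assume by approximation that $f$ and $g$ lie between positive constants. Take $\mu\propto f(x)g(y)\pi$. By \eqref{eq:subadd} and the variational formula,
\begin{align*}
\log\E_\pi[fg]&=\E_\mu\log f+\E_\mu\log g-\KL(\mu\|\pi)\\
&\le\Big(\E_\mu\log f-\tfrac1r\KL(\mu^X\|\pi^X)\Big)+\Big(\E_\mu\log g-\tfrac1r\KL(\mu^Y\|\pi^Y)\Big)
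\le\log\|f\|_r+\log\|g\|_r .\qedhere
\end{align*}
\end{proof}

If $\mu^{Y|X}=\pi^{Y|X}$, then \eqref{eq:subadd} reads $\KL(\mu^Y\|\pi^Y)\le(r-1)\KL(\mu^X\|\pi^X)$. For $r<2$ this is a contraction for one step of the two-node Gibbs sampler. We will need the stronger, two-function form.

\section{Hypercontractivity of the $\varphi^4$ Hamiltonian}\label{sec:main}

We apply Theorem~\ref{thm:twonode} to $(X,Y)=(X_0,X_T)$, in the orthonormal coordinates $\eps^{d/2}\varphi_x$. The operator norm of a nonnegative matrix is at most the maximum of its row and column sums. Hence Lemma~\ref{lem:corr}\ref{gks}--\ref{dss} shows that Assumption~\ref{ass} holds, for every $h$, with
\begin{equation}\label{eq:ks}
\gamma=G^0(0,0),\qquad k_s=G^{s\delta_0+s\delta_T}(0,T).
\end{equation}
To make $J$ finite, we show that $k_s$ decays faster than $s^{-3/2}$, uniformly in the cutoffs.

The change of variables $x\mapsto mx$, $\varphi\mapsto m^{-(d-1)/2}\varphi$ turns $H/m$ into an operator of the form \eqref{eq:H}. Its parameters are $m\eps$, $mL$ and $\lambda m^{d-3}$, its LSI constant is $\rho/m$, and $\bl$ is unchanged. We therefore assume $m=1$ in the next three statements and in the proofs of Theorems~\ref{thm:main} and~\ref{thm:weak}.

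\begin{lemma}\label{lem:spectral}
Let $m=1$. Then $\gamma\le\frac12$, and for $M\ge0$,
\begin{equation}\label{eq:gammaM}
G^M(0,t)\le\gamma_Me^{-|t|},\qquad M\gamma_M^2\le3(1+\bl),\qquad\frac1{\gamma_M}\le\frac1\gamma+M .
\end{equation}
Moreover, if $0\le f\le S$ and $\eps^d\sum_xf(t,x)\le Q$ for every $t$, then
\begin{equation}\label{eq:bubble}
\lambda\int f(z)^2\,\rd z\le4\bl\,Q^{16/17}.
\end{equation}
\end{lemma}
\begin{proof}
We combine the spectral representation of $S$ with Lemma~\ref{lem:corr}. The details are in Appendix~\ref{app:spectral}.
\end{proof}

For a Gaussian field, pinning a slice with strength $u$ divides its zero-momentum correlations by exactly $1+\kappa u$, where $\kappa=G^\omega(0,0)$. The next lemma shows that this is nearly true for the interacting field. The admissible range of $u$ is a high power of the added mass.

\begin{lemma}[One pinned slice]\label{lem:pin}
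Let $m=1$, and let $M,s\ge0$ satisfy
\begin{equation}\label{eq:theta}
\vartheta:=4000\,\bl\,\gamma_M^{16/17}(1+\gamma s)^{1/17}\le\tfrac12 .
\end{equation}
Let $\omega=M+s'\delta_T$ be such that $\kappa:=G^\omega(0,0)\ge\gamma_M/2$. Then for each $u\in[0,s]$ there is a function $\theta_u\ge0$ on $\R$ with $\int\theta_u\le\vartheta$ such that, for all $t$,
\begin{equation}\label{eq:pin}
(1+\kappa u)\,G^{\omega+u\delta_0}(0,t)\le G^\omega(0,t)+\int\theta_u(t')\,G^\omega(t',t)\,\rd t' .
\end{equation}
\end{lemma}
\begin{proof}
Write $S_u=S^{\omega+u\delta_0}$, $q_u(t)=G^{\omega+u\delta_0}(0,t)$ and $Q_u=\sup_tq_u(t)$. Differentiating the weight gives
\begin{equation}\label{eq:riccati}
-\partial_uS_u(z,z')=\eps^d\sum_{w\in\{0\}\times\Lambda}\Big(S_u(z,w)S_u(w,z')+\frac12u_4^{\omega+u\delta_0}(z,z',w,w)\Big).
\end{equation}
We take $z=0$ and sum $z'$ over the slice at time $t$. By spatial translation invariance and Lemma~\ref{lem:corr}\ref{gks} and~\ref{tree},
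\[
-\partial_uq_u(t)=q_u(0)q_u(t)-e_u(t),\qquad0\le e_u(t)\le3\lambda Q_u\int b_u(t')\,G^\omega(t',t)\,\rd t',
\]
where $b_u(t')=\eps^d\sum_xS_u\big(0,(t',x)\big)^2$. At $t=0$ we get $-\partial_uq_u(0)\le q_u(0)^2$, so $q_u(0)\ge\kappa/(1+\kappa u)$. It follows that
\[
\partial_u\big[(1+\kappa u)q_u(t)\big]\le(1+\kappa u)\,e_u(t).
\]
Integrating in $u$ proves \eqref{eq:pin} with $\theta_u=3\lambda\int_0^u(1+\kappa v)Q_vb_v\,\rd v$.

It remains to bound $\Theta_u=\int\theta_u(t')\rd t'$, which is continuous and increasing in $u$, with $\Theta_0=0$. Suppose that $\Theta_u\le1$. Since $G^\omega\le G^M\le\gamma_M$, inequality \eqref{eq:pin} gives $(1+\kappa v)Q_v\le2\gamma_M\le4\kappa$ for $v\le u$. By \eqref{eq:bubble}, $\lambda\int b_v\le4\bl Q_v^{16/17}$. Therefore
\[
\Theta_u\le48\,\bl\,\kappa\int_0^u\Big(\frac{4\kappa}{1+\kappa v}\Big)^{16/17}\rd v
\le4000\,\bl\,\kappa^{16/17}(1+\kappa u)^{1/17}\le\vartheta,
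\]
where we used $\kappa\le\gamma_M\le\gamma$. As $\vartheta\le\frac12$, continuity shows that $\Theta_u\le\vartheta$ on all of $[0,s]$.
\end{proof}

We record two consequences of \eqref{eq:theta}. First take $s'=0$, so that $\kappa=\gamma_M$, and from now on let $q_u(t)=G^{M+u\delta_0}(0,t)$. By \eqref{eq:gammaM} we have $\chi_M\le2\gamma_M$, and so for $u\le s$,
\begin{equation}\label{eq:q}
\sup_tq_u(t)\le\frac{(1+\vartheta)\gamma}{1+\gamma u},\qquad\int q_u(t)\,\rd t\le\frac{4\gamma}{1+\gamma u}.
\end{equation}
Second, we can remove the added mass. Let $(\omega,t)$ be either $(s\delta_0,0)$ or $(s\delta_0+s\delta_T,T)$, and let $R=G^{\omega+M}$. Lemma~\ref{lem:corr}\ref{res} and its transpose give
\[
G^\omega\le R+M\,R\circ R+M^2\,R\circ G^0\circ R .
\]
We have $R(0,t')\le q_s(t')$, $R(t',t)\le q_s(t'-t)$ and $\chi_0\le1$. Hence \eqref{eq:q} yields
\begin{equation}\label{eq:remove}
G^\omega(0,t)\le G^{\omega+M}(0,t)+\frac{8(M+M^2)\gamma^2}{(1+\gamma s)^2}.
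\end{equation}

\begin{proposition}[Two pinned slices]\label{prop:ks}
Let $m=1$ and $T\ge3$. Then for all $s\ge0$,
\[
k_s\le\gamma\,\min\big\{e^{-T},\ C(1+\bl)^8(1+\gamma s)^{-7/4}\big\}.
\]
\end{proposition}
\begin{proof}
The first bound holds because $k_s\le G^0(0,T)$. For the second, \eqref{eq:gammaM} shows that $\vartheta^{17}\le C(1+\bl)^{25}(1+\gamma s)M^{-8}$. Hence \eqref{eq:theta} holds for
\[
M=C_0(1+\bl)^4(1+\gamma s)^{1/8},
\]
where $C_0\ge2$ is a large universal constant.

We first pin the slice at time $T$. By \eqref{eq:q} and translation invariance in time,
\[
G^{M+u\delta_T}(0,T)\le\min\{\gamma_Me^{-T},2/u\}\qquad\text{for }u\le s .
\]
Formula \eqref{eq:riccati} for that slice, together with $u_4\le0$, gives
\[
\kappa:=G^{M+s\delta_T}(0,0)\ge\gamma_M-\int_0^\infty\min\{\gamma_Me^{-T},2/u\}^2\,\rd u=\gamma_M(1-4e^{-T})\ge\frac{\gamma_M}2 .
\]
We can therefore pin the slice at time $0$ as well, using Lemma~\ref{lem:pin} with $s'=s$ and $t=T$. By \eqref{eq:q}, $G^{M+s\delta_T}(t',T)\le2\gamma/(1+\gamma s)$ for every $t'$. Thus
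\[
G^{M+s\delta_0+s\delta_T}(0,T)\le\frac{4\gamma}{(1+\gamma s)(1+\kappa s)}\le\frac{8M\gamma}{(1+\gamma s)^2}.
\]
In the last step we used $1/\gamma_M\le1/\gamma+M\le M/\gamma$, which gives $\kappa\ge\gamma/(2M)$. Finally, \eqref{eq:remove} shows that $k_s\le16M^2\gamma(1+\gamma s)^{-2}$. Substituting the value of $M$ completes the proof.
\end{proof}

We can now prove the main result. Together with \eqref{eq:blbound}, it gives \eqref{eq:main}.

\begin{theorem}[LSI for the vacuum]\label{thm:main}
There is a universal constant $c>0$ such that, for all $d,\eps,L,\lambda,a,h$ as in \eqref{eq:H},
\[
\rho\ge\frac{c\,m}{\log(2+\bl)} .
\]
\end{theorem}
\begin{proof}
Let $m=1$ and $T\ge3$. In $k_s^2=k_s^{1/7}k_s^{13/7}$, we use the first bound of Proposition~\ref{prop:ks} for the first factor and the second bound for the second factor. With $v=\gamma s$,
\[
J=\int_0^\infty\Big(\frac{k_s}\gamma\Big)^2v(1+v)\,\rd v\le C(1+\bl)^{15}e^{-T/7}\int_0^\infty(1+v)^{-5/4}\,\rd v .
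\]
Hence $J\le1/200$ for $T=C\log(2+\bl)$ with $C$ large. Then $(1+2\sqrt J)^2\le4/3$, and Theorem~\ref{thm:twonode} gives
\[
\E_\nu[f\,P_Tg]\le\|f\|_{4/3}\|g\|_{4/3}\le\|f\|_{4/3}\|g\|_2\qquad\text{for }f,g\ge0 .
\]
Since $P_T$ is a Markov operator, it follows that $\|P_T\|_{L^2\to L^4}\le1$, also on complex functions.

The operators $P_{iy}$, $y\in\R$, are unitary on $L^2(\nu)$. Stein's interpolation theorem, applied to $z\mapsto P_{zT}$ on the strip $0\le\operatorname{Re}z\le1$, shows that $P_{\theta T}$ is a contraction from $L^2$ to $L^{4/(2-\theta)}$ for $\theta\in[0,1]$. Let $f$ be positive, bounded and smooth, with bounded gradient and $\|f\|_2=1$. By H\"older's inequality,
\[
\E_\nu[f\,P_{\theta T}f]\le\|f\|_{4/(2+\theta)} .
\]
As $\theta\downarrow0$, the left side is $1-\theta T\mathcal E(f)+o(\theta)$, and the right side is $1-\frac\theta4\Ent_\nu(f^2)+o(\theta)$. Thus $\Ent_\nu(f^2)\le2T\,\E_\nu|\nabla f|^2$, which means that $\rho\ge1/T$.
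\end{proof}

For the anharmonic crystal, Theorem~\ref{thm:main} gives $\rho\ge cm/\log(2+\lambda m^{-3})$ in every dimension and volume. In general, the theorem of \citet{gross75} turns the LSI into
\begin{equation}\label{eq:hyper}
\|P_t\|_{L^p(\nu)\to L^q(\nu)}\le1\qquad\text{whenever }1<p\le q\text{ and }q-1\le(p-1)e^{\rho t}.
\end{equation}
In particular, a normalized eigenfunction $\psi'$ of $H$ with energy $E$ satisfies $\|\psi'/\psi\|_{L^q(\nu)}\le(q-1)^{(E-E_0)/\rho}$ for all $q\ge2$. Also, Theorem~3.3 of \citet{yuan}, applied to \eqref{eq:diffusion}, gives $\KL(\mu P_t\|\nu)\le e^{-\rho t}\KL(\mu\|\nu)$ for all $t\ge0$.

Next we remove the cutoffs. Fix $d\in\{1,2\}$, $\lambda>0$ and $h=0$. Consider a sequence of models with $\eps\to0$, whose side length is either a fixed $L$ or tends to $L=\infty$. Assume that the bare masses are chosen so that the gaps converge to some $m\in(0,\infty)$. For a smooth compactly supported $f$, let $X_t(f)=\langle X_t,f\rangle$. The spectral representation in Appendix~\ref{app:spectral} gives uniform bounds on $\E X_t(f)^2/|f|^2$ and shows that $\E(X_t(f)-X_{t'}(f))^2\le|t-t'||f|^2$. Hence the finite-dimensional distributions of this field converge along subsequences.

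\begin{corollary}[Continuum and infinite volume limits]\label{cor:limit}
Let
\[
\rho_*=\frac{cm}{\log(2+\lambda m^{d-3}+\lambda m^{-3}L^{-d})}.
\]
Every limit field as above has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\Phi$ is smooth and bounded with bounded gradient, then $F=\Phi(X_0(f_1),\dots,X_0(f_k))$ satisfies
\[
\Ent(F^2)\le\frac2{\rho_*}\,\E\Big\|\sum_i\partial_i\Phi\cdot f_i\Big\|_{L^2}^2 .
\]
\item Let $F,F'\ge0$ be measurable with respect to the field at times $\le0$ and at times $\ge t$, respectively, where $t\ge0$. Then $\E[FF']\le\|F\|_p\|F'\|_q$ whenever $p,q>1$ and $(p-1)(q-1)\ge e^{-\rho_*t}$.
\end{enumerate}
\end{corollary}
\begin{proof}
By \eqref{eq:main}, after decreasing $c$, all but finitely many models in the sequence have $\rho\ge\rho_*$. For these models, (i) is the LSI, and (ii) follows from \eqref{eq:hyper} and the Markov property of \eqref{eq:diffusion}. For bounded continuous functions of finitely many variables $X_t(f)$, both inequalities pass to the limit in law. Such functions are dense in $L^p$ and $L^q$ of the two $\sigma$-algebras, so (ii) follows in general by Fatou's lemma.
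\end{proof}

\section{Analysis with small coupling}\label{sec:small}

For the free field, $\rho=2m$. The interpolation step in Theorem~\ref{thm:main} loses a constant factor, so it cannot recover this value. When $\bl$ is small, it is enough to pin one slice, and this loss can be avoided. We use the following form of the multiscale criterion of \citet{bb}, whose proof is the entropy conservation argument of \citet{ce}.

\begin{lemma}\label{lem:criterion}
Let $\nu$ be a distribution on $\R^N$ with all exponential moments. Suppose that for all $s\ge0$ and $u\in\R^N$, the tilt of $\nu$ by $e^{-s|x|^2/2+\langle u,x\rangle}$ has covariance of operator norm at most $\kappa_s$. If $\gamma>0$ and
\[
\mathcal D:=\int_0^\infty\Big(\kappa_s-\frac\gamma{1+\gamma s}\Big)_+\rd s<\infty,
\]
then $\nu$ satisfies an LSI with constant $e^{-\mathcal D}/\gamma$.
\end{lemma}
\begin{proof}
We integrate Lemma~\ref{lem:debruijn} with Gr\"onwall's inequality. The details are in Appendix~\ref{app:criterion}.
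\end{proof}

\begin{theorem}[Nelson's constant at weak coupling]\label{thm:weak}
For all parameters as in \eqref{eq:H}, we have $\rho\ge2m\,(1-C\bl^{1/2})$.
\end{theorem}
\begin{proof}
Let $m=1$. We may assume that $\bl$ is smaller than a universal constant, since otherwise the claim is trivial for large $C$. By Lemma~\ref{lem:corr}\ref{dss}, Lemma~\ref{lem:criterion} applies with $\kappa_s=G^{s\delta_0}(0,0)$. Put $y=1+\gamma s$. For every $M$ satisfying \eqref{eq:theta}, inequalities \eqref{eq:q} and \eqref{eq:remove} give
\[
\frac1\gamma\Big(\kappa_s-\frac\gamma y\Big)\le\frac\vartheta y+\frac{4(M+M^2)}{y^2}.
\]
For $y\le1/\bl$ we take $M=0$, so that $\vartheta\le C\bl y^{1/17}$. For $y>1/\bl$ we take $M=y^{1/4}$, so that $\vartheta\le C\bl y^{-1/17}$ by \eqref{eq:gammaM}. In both cases $\vartheta\le\frac12$. Hence
\[
\mathcal D\le C\bl\int_1^{1/\bl}y^{-16/17}\,\rd y+C\int_{1/\bl}^\infty\big(\bl y^{-18/17}+y^{-3/2}\big)\rd y\le C\bl^{1/2}.
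\]
Since $\gamma\le\frac12$, we conclude that $\rho\ge2e^{-\mathcal D}\ge2(1-C\bl^{1/2})$.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that the LSI constant of the $\varphi^4$ vacuum agrees with the mass gap up to a logarithm of the coupling, uniformly in the cutoffs for $\varphi^4_2$ and $\varphi^4_3$. Corollary~\ref{cor:limit} applies to every limit point of the regularization \eqref{eq:H}. We have not studied the uniqueness of these limit points. The following questions remain open.
\begin{itemize}
\item Is the logarithm necessary? It comes from bounding every tilt by the one at zero field, which is atypical near the critical point. A bound $\rho\ge cm$ would also cover the limit $\lambda\to\infty$.
\item What happens at low temperature in a nonzero uniform field? Our lower bound involves the gap at $h=0$, which then closes as $L\to\infty$. It would be natural to replace it by the gap in the field.
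\item Can the result be extended to other polynomials or to vector fields? Theorem~\ref{thm:twonode} is not specific to $\varphi^4$, but our verification of Assumption~\ref{ass} relies on inequalities of Ising type.
\end{itemize}

\appendix
\section{Supplementary lemmas}\label{app}

\subsection{Inequalities for finite ferromagnets}\label{app:finite}

A finite $\varphi^4$ ferromagnet is a distribution with density proportional to
\[
\exp\Big(-\frac12\sum_{z,z'}A_{zz'}\varphi_z\varphi_{z'}-\frac g4\sum_z\varphi_z^4+\sum_zb_z\varphi_z\Big),
\]
where $g>0$ and $A$ is symmetric with nonpositive off-diagonal entries. The diagonal of $A$ and the field $b$ are arbitrary. In this subsection, $\langle\cdot\rangle$, $S$ and $u_4$ refer to $b=0$, and a semicolon denotes a covariance. We use the following known facts.
\begin{enumerate}[label=(\alph*)]
\item The distribution is associated for every $b$ (FKG). The function $S$ is nonnegative and decreasing in each $A_{zz}$ (Griffiths), and $u_4\le0$ (Lebowitz). See \citet{simon}.
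\item For every $b$, $\Cov(\varphi_z,\varphi_{z'})\le S(z,z')$. This is due to \citet{dss}, and the $\varphi^4$ form is stated in \citet[Section~2]{bd}.
\item The inequality of \citet{ag} holds in the form
\begin{equation}\label{eq:AG}
-u_4(z_1,z_2,z_3,z_4)\le3g\sum_zS(z_2,z)S(z_4,z)\,\langle\varphi_{z_1}\varphi_{z_3};\varphi_z^2\rangle .
\end{equation}
\end{enumerate}
We recall how \eqref{eq:AG} follows from the Ising form of the inequality. For a zero-field Ising model with weight $\exp(\sum_{\{i,j\}}J_{ij}\sigma_i\sigma_j)$ and $J_{ij}\ge0$, that form reads
\[
-u_4(1,2,3,4)\le\sum_{i,j}J_{ij}\langle\sigma_2\sigma_j\rangle\langle\sigma_4\sigma_j\rangle\langle\sigma_1\sigma_3;\sigma_i\sigma_j\rangle
+\langle\sigma_1\sigma_3\rangle\sum_{j\in\{1,3\}}\langle\sigma_2\sigma_j\rangle\langle\sigma_4\sigma_j\rangle,
\]
where the first sum runs over ordered pairs. By \citet{sg}, the field is a limit, with all moments, of $\varphi_z=(3g)^{-1/4}n^{-3/4}\sum_{j\in B_z}\sigma_j$ as $n\to\infty$. Here $B_z$ is a block of $n$ exchangeable spins with internal couplings $n^{-1}(1+o(1))$, and couplings between blocks are $O(n^{-3/2})$.

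We sum the Ising inequality over four blocks. For $j\in B_z$, exchangeability gives $\langle\varphi_{z'}\sigma_j\rangle=(3g)^{1/4}n^{-1/4}\langle\varphi_{z'}\varphi_z\rangle$. Also $n^{-1}\sum_{i,j\in B_z}\sigma_i\sigma_j=(3g)^{1/2}n^{1/2}\varphi_z^2$. Hence the pairs $i,j$ in a common block produce the right side of \eqref{eq:AG} in the limit, and all remaining terms are $O(n^{-1/2})$.

\subsection{Proof of Lemma \ref{lem:corr}}\label{app:corr}
\begin{proof}
Replace time by $\eta\Z/\beta\Z$, where $T/\eta$ and $\beta/\eta$ are even integers, and consider the weight
\[
\exp\Big(-\sum_t\Big[\frac{|X_{t+\eta}-X_t|^2}{2\eta}+\eta V(X_t)\Big]\Big).
\]
This is a finite $\varphi^4$ ferromagnet with $g=\lambda\eta\eps^d$. It remains one after adding masses, pinnings and fields. We first prove the statements for this model, with $\int\rd z=\eta\eps^d\sum_z$.

Statements \ref{gks} and \ref{dss} are (a) and (b). Since $u_4\le0$, we have $\langle\varphi_{z_1}\varphi_{z_3};\varphi_z^2\rangle\le2S(z_1,z)S(z_3,z)$. Inserting this in \eqref{eq:AG} gives \ref{tree}, which is the tree bound of \citet{bfs}. The infrared bound of \citet{fss} states that $\int\hat S(t,p)\rd t\le(\sum_i4\eps^{-2}\sin^2(\eps p_i/2))^{-1}$ for $p\ne0$, and this implies \ref{ir}.

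For \ref{res}, let $\varphi$ have the law that defines $S^\omega$. Let $Y=M\varphi+\sqrt M\xi$, where the $\xi_z$ are independent centered Gaussians of variance $(\eta\eps^d)^{-1}$. Given $Y$, the field is a ferromagnet with added mass $\omega+M$ and external field $Y$. Put $\alpha_z(Y)=\E[\varphi_z\,|\,Y]$. By (b),
\[
S^\omega(z,z')=\E\Cov(\varphi_z,\varphi_{z'}\,|\,Y)+\Cov(\alpha_z(Y),\varphi_{z'})\le S^{\omega+M}(z,z')+\Cov(\alpha_z(Y),\varphi_{z'}).
\]
The derivatives of $\alpha_z$ are conditional covariances. So by (b) again, $\int S^{\omega+M}(z,w)Y_w\,\rd w-\alpha_z(Y)$ is an increasing function of $Y$. Since $(\varphi,\xi)$ is associated,
\[
\Cov(\alpha_z(Y),\varphi_{z'})\le\int S^{\omega+M}(z,w)\Cov(Y_w,\varphi_{z'})\,\rd w=M\,(S^{\omega+M}\circ S^\omega)(z,z').
\]

For \ref{mass}, we differentiate in the added mass:
\[
-\partial_MS^M(0,z)=\frac12\int\langle\varphi_0\varphi_z;\varphi_w^2\rangle\,\rd w=(S^M\circ S^M)(0,z)+\frac12\int u_4^M(0,w,z,w)\,\rd w .
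\]
Summing over the slice at time zero and using $u_4\le0$ gives the bound on $\gamma_{M_1}-\gamma_{M_2}$. Integrating over all $z$ and using \eqref{eq:AG} gives
\[
-\partial_M\chi_M\ge\chi_M^2-3\lambda\Big(\int S^M(0,w)^2\rd w\Big)(-\partial_M\chi_M).
\]
Since $S^M\le S^0$, we obtain $\partial_M(1/\chi_M)\ge(1+3\lambda\int S^2)^{-1}$, and the bound on $M\chi_M$ follows.

Finally, we let $\eta\to0$ and then $\beta\to\infty$, with $\eps$ and $L$ fixed. The discrete model is the skeleton of a Brownian loop, weighted by a Riemann sum of $V$. For every $K$, the function $V(\varphi)-K|\varphi|$ is bounded below. Dominated convergence and the Feynman--Kac formula therefore apply to continuous functions of finitely many slices with at most exponential growth. As $\eta\to0$, their expectations converge to those of the periodic process defined by $e^{-\beta H}$. As $\beta\to\infty$, they converge to those of the stationary process, because the ground state is simple. Association is preserved under these limits.

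The time integrals in \ref{tree}--\ref{ir} involve only two-point functions, which are dominated by the one with $\omega=0$. For fixed $\beta$, that function is bounded uniformly in $\eta$. In the limit $\eta\to0$, the eigenfunction expansion and $\int\varphi_x\psi^2\rd\varphi=0$ bound it by a constant times $e^{-m|t|}$ for $|t|\le\beta/2$. This constant may depend on the model, but not on $\beta\ge2$. Hence the time integrals converge as well.
\end{proof}

\subsection{Proof of Lemma \ref{lem:spectral}}\label{app:spectral}
\begin{proof}
Let $h=0$, and let $e\in\R^\Lambda$ be a unit vector. The function $\langle e,\cdot\rangle$ is centered under $\nu$, and its Dirichlet form is $\frac12$. By the spectral theorem, there is a probability measure $\varrho_e$ on $[m,\infty)$ with
\[
\E\big[\langle e,X_0\rangle\langle e,X_t\rangle\big]=\int\frac{e^{-E|t|}}{2E}\,\varrho_e(\rd E).
\]
Let $m=1$. Taking for $e$ a real Fourier mode gives this representation for $\hat S(t,p)$. Thus $0\le\hat S(t,p)\le\frac12$, and in particular $\gamma=\hat S(0,0)\le\frac12$. Put $\chi(p)=\int\hat S(t,p)\rd t=\int E^{-2}\varrho_e(\rd E)$. Lemma~\ref{lem:corr}\ref{ir} and Jensen's inequality give
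\[
\chi(p)\le\min\Big\{1,\frac{\pi^2}{4|p|^2}\Big\}\le\frac4{1+|p|^2},\qquad\hat S(t,p)\le\frac12\chi(p)^{1/2}\le(1+|p|^2)^{-1/2}.
\]
It follows from \eqref{eq:bl} that
\begin{equation}\label{eq:fourier}
\lambda L^{-d}\sum_p\int\hat S(t,p)^{18/17}\,\rd t\le4\bl .
\end{equation}
For $f$ as in the lemma, we have $f^2\le f^{16/17}S^{18/17}$. The H\"older and Hausdorff--Young inequalities give
\[
\eps^d\sum_xf(t,x)^2\le Q^{16/17}\Big(\eps^d\sum_xS(t,x)^{18}\Big)^{1/17}\le Q^{16/17}L^{-d}\sum_p\hat S(t,p)^{18/17}.
\]
Integrating in $t$ and using \eqref{eq:fourier} proves \eqref{eq:bubble}.

The function $G^M(0,t)$ has a representation of the same type. Since $G^M(0,t)\le G^0(0,t)\le\gamma e^{-|t|}$, its spectral measure is also carried by $[1,\infty)$. This gives the first bound in \eqref{eq:gammaM}. By Parseval's identity, $\hat S\le1$ and \eqref{eq:fourier}, we have $\lambda\int S^2\le4\bl$. Jensen's inequality and Lemma~\ref{lem:corr}\ref{mass} then give $M\gamma_M^2\le M\chi_M/4\le(1+12\bl)/4$, which implies the second bound. Finally, $\int G^M(0,t)^2\rd t\le\gamma_M^2$. By Lemma~\ref{lem:corr}\ref{mass}, $\gamma_M$ is Lipschitz in $M$ with $-\partial_M\gamma_M\le\gamma_M^2$ almost everywhere, and the third bound follows.
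\end{proof}

\subsection{Proof of Lemma \ref{lem:criterion}}\label{app:criterion}
\begin{proof}
Let $\mu=F\nu$, where $F$ is smooth, has bounded gradient and lies between two positive constants. Let $Z_s=sX+W_s$, and let $D(s)$ be as in Lemma~\ref{lem:debruijn}. By the chain rule,
\[
\ell(s):=\KL(\mu\|\nu)-D(s)=\E_\mu\KL\big(\mu(\cdot\,|\,Z_s)\,\|\,\nu(\cdot\,|\,Z_s)\big).
\]
All linear tilts of $\nu(\cdot\,|\,Z_s)$ have covariance at most $\kappa_s$, so unit linear functions are $\sqrt{\kappa_s}$-sub-Gaussian under it. Lemma~\ref{lem:debruijn} and \eqref{eq:DV} give $-\ell'\le\kappa_s\ell$. Therefore
\[
\KL(\mu\|\nu)=\ell(0)\le e^{\mathcal D}(1+\gamma s)\,\ell(s).
\]

Let $\Psi(y,y')=y\log(y/y')-y+y'$. Under any distribution, $\Ent(F)\le\E\Psi(F,y')$ for every constant $y'>0$. We apply this conditionally on $Z_s$, with $y'=F(Z_s/s)$. With a standard Gaussian vector $\xi$, we obtain
\[
\ell(s)\le\E_\nu\Psi\big(F(X),F(X+\xi/\sqrt s)\big).
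\]
By Taylor's formula and dominated convergence, $s$ times the right side tends to $\frac12I(\mu\|\nu)$ as $s\to\infty$. Hence $\KL(\mu\|\nu)\le\frac12\gamma e^{\mathcal D}I(\mu\|\nu)$.
\end{proof}

\end{document}
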